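\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\liesp}{\mathfrak{sp}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Isom}{Isom}
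\DeclareMathOperator{\im}{im}

\begin{document}

\title[Anti-holomorphic involutions and nonnegative curvature]
{Anti-holomorphic involutions of affine varieties and nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study closed manifolds with a good complexification, that is, real loci of
smooth affine varieties whose inclusion in the complex locus is a homotopy
equivalence. Totaro asked whether these are exactly the closed manifolds that
admit a metric of nonnegative sectional curvature. We show that the answer is
negative in every dimension at least $19$. Our examples are not even homotopy
equivalent to closed manifolds of nonnegative Ricci curvature. We also prove that
the fundamental group of a manifold with a good complexification is virtually
abelian whenever it is residually finite. This extends work of Kulkarni, Totaro,
Biswas--Mj and Biswas--Mj--Parameswaran.
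\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%

Let $U$ be a smooth complex affine variety defined over $\R$, and let
$\alpha:U\lra U$ be the corresponding anti-holomorphic involution. Let $M$ be a
closed connected manifold. The pair $(U,\alpha)$ is a good complexification of $M$
if the fixed point locus $U^\alpha$ is diffeomorphic to $M$ and the inclusion
$$
U^\alpha\,\hookrightarrow\, U
$$
is a homotopy equivalence. The basic example is a compact Lie group inside its
complexification.

Kulkarni \cite{Ku} proved that such a manifold has $\chi(M)\geq 0$. Totaro
\cite{To} showed that its odd Betti numbers vanish if $\chi(M)>0$, and that its
Pontryagin numbers vanish if $\chi(M)=0$. He also constructed good
complexifications of all the closed manifolds then known to have nonnegative
sectional curvature. Guided by this and by the work of Lempert--Sz\H{o}ke
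\cite{LS}, he asked whether a closed manifold has a good complexification if and
only if it admits a metric of nonnegative sectional curvature.

Biswas--Mj \cite{BM} gave a positive answer in dimension three. In arbitrary
dimension, Biswas--Mj--Parameswaran \cite{BMP} proved an analogue of the
Cheeger--Gromoll splitting theorem: a finite covering of $M$ fibers over a torus,
and all finite coverings of the fiber have $b_1=0$.

Our first aim is to answer Totaro's question in the negative. We construct a
sphere bundle
$$
S^2\,\lra\, M\,\lra\, (S^1)^7\times (S^2)^5
$$
which has a good complexification and is not homotopy equivalent to any closed
manifold of nonnegative Ricci curvature. The same holds for the product of $M$ with
any torus, so there are examples in all dimensions $n\geq 19$
(Theorem \ref{thm-examples}).

We then turn to the fundamental group. Under nonnegative curvature it is virtually
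abelian \cite{CG}. For good complexifications, the splitting theorem of \cite{BMP}
gives no information when all finite coverings have $b_1=0$, as happens for
irreducible lattices of higher rank. We prove that if $M$ has a good
complexification, then the largest residually finite quotient of $\pi_1(M)$ contains
$\Z^k$ with finite index, for some $k\leq\dim M$ (Theorem \ref{thm-pi1}).
Consequently, every finite dimensional representation of $\pi_1(M)$, over any field,
has virtually abelian image, and no closed locally symmetric manifold of noncompact
type has a good complexification.

This second part starts from the treatment of anti-holomorphic involutions by
Biswas--Garc\'{\i}a-Prada \cite{BG}. For a compact Riemann surface with an
anti-holomorphic involution $\alpha$, and a complex group with compact conjugation
$\tau$, they describe one involution of the moduli space of Higgs bundles in two
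ways. On the Dolbeault side it is anti-holomorphic, and it fixes the
$(\alpha,\tau)$-real objects. On the Betti side it is induced by the action of
$\alpha$ on the fundamental group. On a good complexification $\alpha$ is homotopic
to the identity, so the Betti side of such a comparison is trivial. We make the
comparison for the cohomology of flat bundles with finite monodromy, and find that no
finite covering of $U$ has a compactification with nonzero holomorphic forms of
positive degree. Fixed point theorems for $p$-groups then control the finite
quotients of $\pi_1(M)$. The examples, in turn, are associated to
$(\alpha,\tau)$-real principal bundles.

Three questions are left open. Our examples have infinite fundamental group, and the
obstruction is a torsion invariant, so we do not decide Totaro's question for simply
connected manifolds or up to finite coverings. We do not address whether nonnegative
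curvature implies the existence of a good complexification. Finally, we do not prove
that $\pi_1(M)$ is always residually finite.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Good complexifications and nonnegative curvature}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Good complexifications}\label{sec-good}

Varieties are irreducible, and closed manifolds are smooth and connected. A
{\bf real structure} on a complex quasiprojective variety $U$ is an anti-holomorphic
involution $\alpha$ such that $\overline{f\circ\alpha}$ is regular for every locally
defined regular function $f$. By Galois descent, this is the same as a model of $U$
over $\R$, whose set of real points is $U^\alpha$.

\begin{definition}
A {\bf good complexification} of a closed manifold $M$ is a smooth complex affine
variety $U$ with a real structure $\alpha$, such that $U^\alpha$ is diffeomorphic to
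$M$ and the inclusion $U^\alpha\hookrightarrow U$ is a homotopy equivalence.
\end{definition}

We identify $M$ with $U^\alpha$. Note that $\dim_\C U=\dim_\R M$. The inclusion $i$
satisfies $\alpha\circ i=i$. Composing with a homotopy inverse of $i$ gives
\begin{equation}\label{homotopic}
\alpha\,\simeq\,\Id_U .
\end{equation}

For $m\geq 1$, the quadric
$$
Q_m\,=\,\{x\in\C^{m+1}\;:\; x_0^2+\cdots+x_m^2=1\}
$$
is diffeomorphic to the tangent bundle of $S^m$, with its real locus as the zero
section. So it is a good complexification of $S^m$. A product of good
complexifications is again one. Since $S^m$ is Zariski dense in $Q_m$, a map between
products of spheres given by real polynomials extends to a morphism, defined over
$\R$, between the corresponding products of quadrics.

\subsection{Finite coverings}

The following is well known; compare \cite{To,BMP}.

\begin{proposition}\label{prop-cover}
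Let $(U,\alpha)$ be a good complexification of $M$. Let $U'\lra U$ be a connected
finite covering, and let $M'\subset U'$ be the inverse image of $M$. Then $\alpha$
lifts to a real structure $\alpha'$ on $U'$, and $(U',\alpha')$ is a good
complexification of $M'$.
\end{proposition}

\begin{proof}
By the Riemann existence theorem \cite[Expos\'e XII, Th\'eor\`eme 5.1]{SGA}, finite
coverings of $U$, and maps between them, are algebraic. In particular $U'$ is a smooth
affine variety. Since $M\hookrightarrow U$ is a homotopy equivalence, so is
$M'\hookrightarrow U'$.

Fix $x_0\in M$ and a point $x_0'\in M'$ over it. The map $\alpha$ acts trivially on
$\pi_1(U,x_0)=\pi_1(M,x_0)$. Hence it has a unique lift $\alpha'$ fixing $x_0'$. This
lift is an anti-holomorphic involution, and it is a real structure by the Riemann
existence theorem. Its restriction to the connected manifold $M'$ is a deck
transformation with a fixed point, so it is the identity. Every fixed point of
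$\alpha'$ lies over $M$. Therefore $(U')^{\alpha'}=M'$.
\end{proof}

\subsection{Deck transformations and Ricci curvature}

For a space $N$, let $\cE(N)$ be the group of homotopy classes of homotopy
equivalences $N\lra N$. For a closed manifold $M$ with universal covering
$\widetilde M$, the deck transformations define a homomorphism
$$
\mu_M\,:\,\pi_1(M)\,\lra\,\cE(\widetilde M).
$$
A homotopy equivalence between closed manifolds lifts to an equivariant map of
universal coverings which is again a homotopy equivalence. So, up to isomorphism,
$\mu_M$ depends only on the homotopy type of $M$.

We recall the theorem of Cheeger--Gromoll \cite[Theorem 3 and its proof]{CG}.

\begin{theorem}\label{thm-cg}
The universal covering of a closed Riemannian manifold of nonnegative Ricci curvature
is isometric to $N'\times\R^l$, with $N'$ closed and simply connected. Its isometry
group is $\Isom(N')\times\Isom(\R^l)$.
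\end{theorem}

\begin{proposition}\label{prop-obstruction}
Let $M$ be a closed manifold with abelian fundamental group which is homotopy
equivalent to a closed manifold of nonnegative Ricci curvature. Assume that
$\widetilde M$ is homotopy equivalent to a closed manifold $N$, and let $p$ be an odd
prime not dividing $\chi(N)$. If $(\Z/p\Z)^r$ is a quotient of the image of $\mu_M$,
then
$$
2r\,\leq\,\dim N .
$$
\end{proposition}

\begin{proof}
We may assume that $M$ itself has nonnegative Ricci curvature. Write
$\widetilde M=N'\times\R^l$ as in Theorem \ref{thm-cg}. The closed manifolds $N$ and
$N'$ are homotopy equivalent, so they have the same dimension and the same Euler
characteristic.

Let $A$ be the closure of the image of $\pi_1(M)$ in $\Isom(N')$. It is a compact
abelian Lie group, so $A=A^0\times A_1$, where $A^0$ is a torus and $A_1$ is finite.
Under the projection $\widetilde M\lra N'$, the homomorphism $\mu_M$ becomes the
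composition
$$
\pi_1(M)\,\lra\, A\,\lra\,\cE(N').
$$
The second map is trivial on $A^0$. Hence $(\Z/p\Z)^r$ is a subquotient of the finite
abelian group $A_1$, and so $A_1$ has a subgroup $V\cong(\Z/p\Z)^r$.

Since $V$ is a $p$-group, $\chi((N')^V)\equiv\chi(N')\not\equiv 0$ modulo $p$. So $V$
fixes a point $x\in N'$. An isometry fixing $x$ is determined by its differential at
$x$, and hence $T_xN'$ is a faithful real representation of $V$. As $p$ is odd, each
nontrivial irreducible real representation of $V$ has dimension two and a kernel of
index $p$. A faithful representation has at least $r$ such summands.
\end{proof}

\begin{remark}
The use of the closure of the deck group in $\Isom(N')$ goes back to Cheeger--Gromoll;
see also \cite{Wi}. Obstructions to nonnegative curvature for bundles over manifolds
with infinite fundamental group were derived from the splitting theorem in
\cite{OW,BK}.
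\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Real bundles on good complexifications}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Real orthogonal bundles}

Let $(U,\alpha)$ be a good complexification of $M$. Let $e:U\lra\End(\C^m)$ be a
morphism such that
\begin{equation}\label{projector}
e(x)^2\,=\,e(x)\,=\,e(x)^t,\qquad e(\alpha(x))\,=\,\overline{e(x)}
\end{equation}
for all $x\in U$. The rank $r$ of $e(x)$ is constant, and we assume that $r\geq 2$.
The decomposition $\C^m=\im e(x)\oplus\ker e(x)$ is orthogonal for the quadratic form
$\xi^t\xi$. So this form is nondegenerate on the vector bundle $\im e$.

The orthonormal frames of $\im e$ form a holomorphic principal
$\mathrm{O}(r,\C)$-bundle. Complex conjugation makes it $(\alpha,\tau)$-real in the
sense of \cite[Section 3.2]{BG}, where $\tau(g)=\overline g$ is the compact
conjugation. The associated bundle with fiber $Q_{r-1}$ is
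$$
Q(e)\,=\,\{(x,\xi)\in U\times\C^m\;:\; e(x)\xi=\xi,\ \ \xi^t\xi=1\}.
$$
It has the real structure $(x,\xi)\longmapsto(\alpha(x),\overline\xi)$. The fixed
point locus, denoted by $S(e)$, is the unit sphere bundle of the real vector bundle
on $M$ with fibers $e(x)(\R^m)$.

\begin{proposition}\label{prop-sphere}
The variety $Q(e)$ is a good complexification of $S(e)$.
\end{proposition}

\begin{proof}
It is closed in $U\times\C^m$, hence affine. In the analytic topology it is a locally
trivial holomorphic bundle over $U$ with fiber $Q_{r-1}$, so it is smooth and
connected. The inclusion $S(e)\hookrightarrow Q(e)$ is a map of fiber bundles. On the
bases it is $M\hookrightarrow U$, and on the fibers it is
$S^{r-1}\hookrightarrow Q_{r-1}$. Both are homotopy equivalences. The homotopy exact
sequences and Whitehead's theorem finish the proof.
\end{proof}

\subsection{A real bundle on the seven dimensional quadric}

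Let $\HH$ be the quaternions. Identify $\R^8$ with the space $\HH^2$ of column vectors
so that the first basis vector is $\varepsilon=(1,0)^t$. The compact group $\Sp(2)$ acts
transitively on $S^7\subset\HH^2$, and the stabilizer of $\varepsilon$ is $\Sp(1)$.
We thus have a principal $\Sp(1)$-bundle
\begin{equation}\label{sp2}
\varpi\,:\,\Sp(2)\,\lra\, S^7,\qquad g\,\longmapsto\, g\varepsilon .
\end{equation}

Identify the Lie algebra $\liesp(2)$ of skew-Hermitian quaternionic matrices with
$\R^{10}$, using an orthonormal basis for an invariant inner product. For $x\in\HH^2$,
define $e_0(x)\in\End(\liesp(2))$ by
$$
e_0(x)(\xi)\,=\,(I-xx^*)\,\xi\,(I-xx^*).
$$
The matrix entries of $e_0(x)$ are real polynomials in $x$. The map $e_0(\varepsilon)$
is the orthogonal projection onto $\liesp(1)$, and
$e_0(g\varepsilon)=\Ad(g)\,e_0(\varepsilon)\Ad(g)^{-1}$ for $g\in\Sp(2)$. Hence
$e_0(g\varepsilon)$ is the orthogonal projection onto $\Ad(g)\liesp(1)$. By Zariski
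density, $e_0$ extends to a morphism
$$
e_0\,:\,Q_7\,\lra\,\End(\C^{10})
$$
of rank three satisfying \eqref{projector}.

We need one topological property of \eqref{sp2}.

\begin{proposition}\label{prop-degree}
Let $Z$ be a product of spheres with $\dim Z=7$. If a continuous map $h:Z\lra S^7$
lifts to $\Sp(2)$, then its degree is divisible by three.
\end{proposition}

\begin{proof}
Take cohomology with coefficients in $\Z/3\Z$, and let $s$ generate $H^7(S^7)$. The
ring $H^*(\Sp(2))$ is an exterior algebra on a class $x_3$ of degree three and the
class $\varpi^*s$. The first reduced power satisfies $\cP^1x_3=\pm\varpi^*s$
\cite{BS}. On the other hand, $\cP^1$ is a derivation, and $H^*(Z)$ is generated by
classes pulled back from spheres. So $\cP^1$ vanishes on $H^*(Z)$. If $\widetilde h$ is
a lift of $h$, then $h^*s=\pm\cP^1(\widetilde h^*x_3)=0$.
\end{proof}

\subsection{Polynomial maps to the seven-sphere}

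For $m\geq 1$, consider the classical polynomial map (compare \cite{Lo})
$$
j_m\,:\,S^m\times S^2\,\lra\, S^{m+2},\qquad ((x,c),v)\,\longmapsto\,(x,cv),
$$
where $x\in\R^m$ and $c\in\R$. A point $(x,w)$ with $w\neq 0$ is a regular value with two
inverse images. They are interchanged by $((x,c),v)\longmapsto((x,-c),-v)$. This
involution reverses the orientation of both factors, so it preserves the orientation
of the product. Hence $\deg j_m=\pm 2$. Applying $j_1$, $j_3$ and $j_5$ in succession,
we get a polynomial map
$$
F\,:\,S^1\times(S^2)^3\,\lra\, S^7
$$
of degree $\pm 8$. Explicitly,
$$
F((b,c),u,v,w)\,=\,(b,\ cu_1,\ cu_2,\ cu_3v_1,\ cu_3v_2,\
cu_3v_3w_1,\ cu_3v_3w_2,\ cu_3v_3w_3).
$$
We view $S^1$ as the unit circle in $\C$. Then $F(1,u,v,w)=\varepsilon$.

Fix integers $a\geq 3$ and $1\leq k\leq\binom a3$, and distinct three-element subsets
$I_1,\ldots,I_k$ of $\{1,\ldots,a\}$. Put
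$$
T^k\,=\,(S^1)^k,\qquad Y\,=\,(S^2)^a .
$$
For $y\in Y$, let $y_{I_i}\in(S^2)^3$ consist of the components of $y$ indexed by
$I_i$. Give $\R^8$ the octonion product, with unit $\varepsilon$. This product is
bilinear and preserves $S^7$. Multiplying from left to right, define the polynomial map
\begin{equation}\label{map-f}
\begin{aligned}
f\,:\,T^k\times Y&\,\lra\, S^7\\
(z,y)&\,\longmapsto\, F(z_1,y_{I_1})\,F(z_2,y_{I_2})\cdots F(z_k,y_{I_k}).
\end{aligned}
\end{equation}
It satisfies $f(1,y)=\varepsilon$ for all $y\in Y$.

Let $t_1,\ldots,t_k\in H^1(T^k,\Z)$ and $\nu_1,\ldots,\nu_a\in H^2(Y,\Z)$ be the
standard generators, and let $s$ generate $H^7(S^7,\Z)$. Since the product
$S^7\times S^7\lra S^7$ has a unit, it pulls $s$ back to $s\otimes 1+1\otimes s$.
Therefore
\begin{equation}\label{class-f}
f^*s\,=\,\sum_{i=1}^k\pm 8\,t_i\prod_{l\in I_i}\nu_l .
\end{equation}

\subsection{Good complexifications without nonnegative curvature}

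As noted in Section \ref{sec-good}, the map $f$ extends to a morphism
$(Q_1)^k\times(Q_2)^a\lra Q_7$ defined over $\R$. So $e_0\circ f$ satisfies
\eqref{projector}. Define
$$
M_{a,k}\,:=\,S(e_0\circ f).
$$
This is an $S^2$-bundle over $T^k\times Y$, of dimension $k+2a+2$.

The projection $M_{a,k}\lra T^k$ is a fiber bundle. Since $f(1,y)=\varepsilon$, its
fiber over $1$ is
$$
N\,=\,Y\times S^2\,=\,(S^2)^{a+1},
$$
where the last factor is the unit sphere of $\liesp(1)$. Hence
$\pi_1(M_{a,k})=\Z^k$. The universal covering of $M_{a,k}$ is a bundle over $\R^k$ with
fiber $N$, so it is homotopy equivalent to $N$.

\begin{proposition}\label{prop-kernel}
The kernel of $\mu_{M_{a,k}}$ is contained in $3\Z^k$.
\end{proposition}

\begin{proof}
Let $(m_1,\ldots,m_k)$ be in the kernel, and consider the loop
$$
\gamma(t)\,=\,\big(\exp(2\pi\sqrt{-1}\,m_1t),\ldots,\exp(2\pi\sqrt{-1}\,m_kt)\big),
\qquad t\in[0,1].
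$$
By the homotopy lifting property of \eqref{sp2}, there is a continuous map
$H:[0,1]\times Y\lra\Sp(2)$ with
$$
H(t,y)\,\varepsilon\,=\,f(\gamma(t),y),\qquad H(0,y)\,=\,I .
$$
Then $g(y):=H(1,y)$ lies in $\Sp(1)$. The map
$$
(t,y,\xi)\,\longmapsto\,\big(\gamma(t),\,y,\,\Ad(H(t,y))\xi\big),\qquad (y,\xi)\in N,
$$
trivializes the pullback of $M_{a,k}\lra T^k$ to $[0,1]$. So the monodromy along
$\gamma$ is
$$
\phi\,:\,N\,\lra\, N,\qquad (y,\xi)\,\longmapsto\,(y,\Ad(g(y))\xi).
$$
Under the inclusion of $N$ in the universal covering, the deck transformation given by
$\gamma$ corresponds to $\phi^{\pm1}$ up to homotopy. Hence $\phi$ is homotopic to the
identity.

Fix a unit vector $\xi_0\in\liesp(1)$. It follows that $y\longmapsto\Ad(g(y))\xi_0$ is a
null-homotopic map $Y\lra S^2$. This map is the composition of $g$ with the Hopf
fibration $\Sp(1)\lra S^2$. Lifting the null-homotopy, we deform $g$ into a fiber of
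the Hopf fibration. The fiber is a circle and $Y$ is simply connected, so $g$ is
null-homotopic.

Choose a homotopy $g_t:Y\lra\Sp(1)$ with $g_0=I$ and $g_1=g$. The map
$H(t,y)g_t(y)^{-1}$ takes the value $I$ at $t=0$ and at $t=1$. It therefore defines a
lift to $\Sp(2)$ of
$$
h\,:\,(\R/\Z)\times Y\,\lra\, S^7,\qquad (t,y)\,\longmapsto\, f(\gamma(t),y).
$$
Fix $i$, and restrict $h$ to a copy of $(\R/\Z)\times(S^2)^3$ on which the components of
$y$ outside $I_i$ are constant. The sets $I_1,\ldots,I_k$ are distinct, so
\eqref{class-f} shows that this restriction has degree $\pm 8m_i$. By Proposition
\ref{prop-degree}, $m_i$ is divisible by three.
\end{proof}

\begin{theorem}\label{thm-examples}
Let $a+1<k\leq\binom a3$ and $j\geq 0$. The closed manifold $M_{a,k}\times T^j$ has a
good complexification. If a connected $d$-sheeted covering of it is homotopy equivalent
to a closed manifold of nonnegative Ricci curvature, then $3^{k-a-1}$ divides $d$.

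In particular, for every $n\geq 19$, the $n$-dimensional manifold
$M_{5,7}\times T^{n-19}$ has a good complexification and is not homotopy equivalent to
any closed manifold of nonnegative Ricci curvature.
\end{theorem}

\begin{proof}
By Proposition \ref{prop-sphere}, $Q(e_0\circ f)\times(Q_1)^j$ is a good
complexification of $M:=M_{a,k}\times T^j$.

We have $\pi_1(M)=\Z^k\times\Z^j$, and $\mu_M$ is trivial on $\Z^j$. Let
$$
\lambda\,:\,\Z^k\times\Z^j\,\lra\,(\Z/3\Z)^k
$$
be the reduction of the first component modulo three. Proposition \ref{prop-kernel}
gives $\ker\mu_M\subset\ker\lambda$.

Let $\Lambda\subset\pi_1(M)$ be the subgroup of index $d$ defined by the covering. Then
$\lambda(\Lambda)$ is a quotient of $\mu_M(\Lambda)$. The universal covering is homotopy
equivalent to $N=(S^2)^{a+1}$, and $\chi(N)=2^{a+1}$ is prime to three. Proposition
\ref{prop-obstruction} shows that $\lambda(\Lambda)$ has order at most $3^{a+1}$. So its
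index in $(\Z/3\Z)^k$ is divisible by $3^{k-a-1}$. This index divides $d$.

For the last statement, take $a=5$, $k=7$ and $d=1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Involutions and the fundamental group}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The involution in Betti and Dolbeault cohomology}

Let $X$ be a smooth complex projective variety, and let $D\subset X$ be a simple normal
crossing divisor. We use two results of Deligne \cite[Section 3.2]{De}. The kernel of
the restriction map
\begin{equation}\label{restriction}
H^q(X,\C)\,\lra\, H^q(X\setminus D,\C)
\end{equation}
is a Hodge substructure, and the natural map
$H^0(X,\Omega^q_X(\log D))\lra H^q(X\setminus D,\C)$ is injective.

\begin{proposition}\label{prop-forms}
Let $(U,\alpha)$ be a good complexification, and let $U'\lra U$ be a connected finite
covering. If $X$ is a smooth projective variety birational to $U'$, then
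\begin{equation}\label{no-forms}
H^0(X,\Omega^q_X)\,=\,0\qquad\mbox{for all }\ q>0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\alpha'$ be the real structure given by Proposition \ref{prop-cover}. Condition
\eqref{no-forms} is birationally invariant. By resolution of singularities over $\R$,
we may therefore assume that $U'=X\setminus D$, with $D$ a simple normal crossing
divisor, and that $\alpha'$ extends to $X$.

Let $\omega$ be a holomorphic $q$-form on $X$. Since $\alpha'$ is anti-holomorphic, the
class $(\alpha')^*[\omega]$ has type $(0,q)$. On the other hand, $\alpha'$ acts trivially
on $H^q(U',\C)$ by \eqref{homotopic}. So $[\omega]-(\alpha')^*[\omega]$ lies in the kernel
of \eqref{restriction}. As $q>0$, its component of type $(q,0)$ is $[\omega]$, which then
also lies in the kernel. The injectivity statement above gives $\omega=0$.
\end{proof}

\begin{remark}
The cohomology of $U'$ is that of $U$ with coefficients in a flat bundle with finite
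monodromy. The proof is thus a linear version of the comparison between the Betti and
Dolbeault descriptions of the involution in \cite[Section 4.3]{BG}. For constant
coefficients, the restrictions that \eqref{homotopic} places on the Hodge structure of a
good complexification are due to Kulkarni and Totaro \cite{Ku,To}.
\end{remark}

\subsection{Actions of $p$-groups}

By Hodge symmetry, \eqref{no-forms} implies that $\chi(\cO_X)=1$. This restricts the
finite groups that can act on $X$. The two propositions below are versions of known
fixed point theorems; see Haution \cite{Ha}, and the applications by Xu \cite{Xu} and
Koll\'ar--Zhuang \cite{KZ}. We include proofs of the forms we need.

\begin{proposition}\label{prop-orbit}
Let a finite abelian $p$-group $A$ act on a smooth complex projective variety $X$ of
dimension $n\geq1$ with $\chi(\cO_X)=1$. Then $A$ has an orbit of cardinality at most
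$p^{\lfloor n/(p-1)\rfloor}$.
\end{proposition}

\begin{proof}
Let $d$ be the smallest cardinality of an orbit. It is a power of $p$, and it divides
the cardinality of every orbit.

Let $W$ be a projective $A$-variety of dimension $m$ with an equivariant morphism to $X$.
Then $d$ also divides the cardinality of every orbit in $W$. We claim that $d$ divides
the intersection number $L_1\cdots L_m$ of any $A$-linearized line bundles on $W$. As $W$
has an ample linearized line bundle, we may assume by multilinearity that the $L_i$ are
globally generated. Let $Z\subset W$ be a closed subvariety of positive dimension. Since
$A$ is abelian, $H^0(W,L_i)$ is spanned by eigenvectors for $A$. One of them is not
identically zero on $Z$, and hence not on any translate of $Z$. Its divisor on the sum of
the distinct translates of $Z$ is an invariant cycle. So the intersection of $c_1(L_i)$
with any invariant cycle is represented by an invariant cycle. By induction,
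$L_1\cdots L_m$ is the degree of an invariant zero-cycle, which proves the claim.

A monomial of degree $n$ in the Segre classes of $TX$ is an intersection number of
tautological line bundles on a fiber product of copies of $\mathbb{P}(TX)$ over $X$. The
Chern classes are polynomials with integer coefficients in the Segre classes
\cite[Sections 3.1 and 3.2]{Fu}. Hence $d$ divides all Chern numbers of $X$.

The $n$-th Todd polynomial has integer coefficients after multiplication by
$$
\delta_n\,=\,\prod_{\ell\ \mathrm{prime}}\ell^{\lfloor n/(\ell-1)\rfloor}
$$
(see \cite[Section 1.7]{Hi}). By the Hirzebruch--Riemann--Roch theorem, $d$ divides
$\delta_n\chi(\cO_X)=\delta_n$.
\end{proof}

Recall that a finite group acting faithfully on a smooth complex variety acts
faithfully on the tangent space at any fixed point.

\begin{proposition}\label{prop-pgroup}
Let a finite $p$-group $P$ act faithfully on a smooth complex projective variety $X$ of
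dimension $n\geq1$ satisfying \eqref{no-forms}. Then $P$ can be generated by
$n+\lfloor n/(p-1)\rfloor$ elements. If $p>n+1$, then $P$ is abelian.
\end{proposition}

\begin{proof}
Let $\Phi$ be the Frattini subgroup of $P$. Then $A:=P/\Phi$ is isomorphic to
$(\Z/p\Z)^r$, where $r$ is the minimal number of generators of $P$. The group $A$ acts
faithfully on $X/\Phi$. Let $X'\lra X/\Phi$ be an equivariant projective resolution of
singularities. Holomorphic forms on $X'$ pull back injectively to $X$ under the dominant
rational map $X\dashrightarrow X'$. So $X'$ satisfies \eqref{no-forms}, and
$\chi(\cO_{X'})=1$.

By Proposition \ref{prop-orbit}, there is a point $x'\in X'$ whose stabilizer $A_{x'}$ has
index at most $p^{\lfloor n/(p-1)\rfloor}$. This stabilizer is a diagonalizable subgroup
of $\GL(T_{x'}X')$ of exponent dividing $p$, so its order is at most $p^n$. Hence
$r\leq n+\lfloor n/(p-1)\rfloor$.

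If $p>n+1$, then $A_{x'}=A$, so the image of $x'$ in $X/\Phi$ is fixed by $A$. For a point
$x\in X$ over this image we have $P_x\Phi=P$. Since $\Phi$ lies in every maximal subgroup
of $P$, this forces $P_x=P$. Thus $T_xX$ is a faithful representation of $P$ of dimension
$n<p$. The irreducible representations of $P$ have dimensions that are powers of $p$. So
$T_xX$ is a sum of characters, and $P$ is abelian.
\end{proof}

\subsection{Finite quotients and representations of the fundamental group}

We use two results from group theory. The first is due to Guralnick \cite{Gu} and
Lucchini \cite{Lu}, and it relies on the classification of finite simple groups.

\begin{theorem}\label{thm-gl}
If every Sylow subgroup of a finite group $G$ can be generated by $r$ elements, then $G$
can be generated by $r+1$ elements.
\end{theorem}

A group has {\bf rank} at most $r$ if each of its finitely generated subgroups can be
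generated by $r$ elements.

\begin{theorem}\label{thm-ms}
Let $\Gamma$ be a finitely generated residually finite group whose finite quotients have
bounded rank. Then $\Gamma$ is virtually solvable of finite rank, and it embeds in
$\GL(m,\Q)$ for some $m$.
\end{theorem}

The first assertion is the theorem of Mann--Segal \cite{MS}. The second follows from the
structure theory in \cite{LR}: a finitely generated residually finite solvable group of
finite rank is minimax and virtually torsion-free, and a finite extension of a
torsion-free solvable minimax group is linear over $\Q$.

For a group $\Gamma$, let $\Gamma^{\rm rf}$ be its quotient by the intersection of all its
subgroups of finite index. This is the largest residually finite quotient of $\Gamma$.

\begin{theorem}\label{thm-pi1}
Let $M$ be a closed manifold of dimension $n\geq 1$ with a good complexification. Then
$\pi_1(M)^{\rm rf}$ has a subgroup of finite index isomorphic to $\Z^k$, with $k\leq n$.
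Moreover, every finite quotient of $\pi_1(M)$ has rank at most $2n+1$.
\end{theorem}

\begin{proof}
Let $(U,\alpha)$ be a good complexification, so that $\pi_1(U)=\pi_1(M)$. Let
$\Gamma_2\subset\Gamma_1$ be subgroups of finite index in $\pi_1(M)$, with $\Gamma_2$ normal
in $\Gamma_1$, and let $U_2\lra U_1$ be the corresponding coverings of $U$. The group
$G=\Gamma_1/\Gamma_2$ acts freely and algebraically on $U_2$. Normalize a projective closure
of $U_1$ in the function field of $U_2$, and take an equivariant projective resolution.
This gives a smooth projective variety of dimension $n$, birational to $U_2$, with a
faithful action of $G$. Propositions \ref{prop-forms} and \ref{prop-pgroup} now give the
following, for every such $G$:
\begin{enumerate}
\item for every prime $p$, each $p$-subgroup of $G$ can be generated by $2n$ elements;
\item for every prime $p>n+1$, each $p$-subgroup of $G$ is abelian and can be generated by
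$n$ elements.
\end{enumerate}

By (1) and Theorem \ref{thm-gl}, every subgroup of a finite quotient of $\pi_1(M)$ can be
generated by $2n+1$ elements. This is the last assertion.

The group $\Gamma:=\pi_1(M)^{\rm rf}$ is finitely generated, so by Theorem \ref{thm-ms} it
embeds in $\GL(m,\Z[1/b])$ for some positive integers $m$ and $b$. Choose a prime $p>n+1$
not dividing $b$. For $i\geq 1$, let $\Gamma(i)\subset\Gamma$ be the kernel of reduction modulo
$p^i$. These are normal subgroups of finite index with trivial intersection, and each
$\Gamma(1)/\Gamma(i)$ is a $p$-group. Applying (2) to their inverse images in $\pi_1(M)$, we
see that $\Gamma(1)/\Gamma(i)$ is abelian for all $i$. Hence $\Gamma(1)$ is abelian.

Being finitely generated, $\Gamma(1)$ contains some $\Z^k$ with finite index. Applying (2) to
the quotient $\Z^k/p\Z^k$ gives $k\leq n$.
\end{proof}

\begin{corollary}\label{cor-linear}
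Let $M$ be a closed manifold with a good complexification.
\begin{enumerate}
\item If $\pi_1(M)$ is residually finite, then it is virtually abelian. If in addition $M$
is aspherical, then $M$ is homotopy equivalent to a closed flat manifold.
\item Every finite dimensional representation of $\pi_1(M)$, over any field, has virtually
abelian image.
\item The manifold $M$ is not homotopy equivalent to a closed locally symmetric manifold of
noncompact type and positive dimension.
\end{enumerate}
\end{corollary}

\begin{proof}
The first part of (1) is immediate from Theorem \ref{thm-pi1}. If $M$ is aspherical, then
$\pi_1(M)$ is also torsion-free. A finitely generated, torsion-free, virtually abelian group
is the fundamental group of a closed flat manifold \cite{AK}, and aspherical manifolds with
isomorphic fundamental groups are homotopy equivalent.

By Malcev's theorem, finitely generated linear groups are residually finite. So every
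representation as in (2) factors through $\pi_1(M)^{\rm rf}$.

In the situation excluded by (3), a subgroup of finite index in $\pi_1(M)$ would be a lattice
in a nontrivial connected adjoint semisimple Lie group without compact factors. Such a
lattice is linear, and it is not virtually abelian by the Borel density theorem. This
contradicts (2), applied to a finite covering of $M$.
\end{proof}

\begin{remark}
In dimension three, Corollary \ref{cor-linear} follows from the classification by
Biswas--Mj \cite{BM}. If all finite coverings of $M$ have $b_1=0$, which is the case not
constrained by the splitting theorem of \cite{BMP}, then $k=0$ in Theorem \ref{thm-pi1}.
So $M$ then has only finitely many connected finite coverings.
\end{remark}

\end{document}
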